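\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
\newcommand{\CAT}{\mathrm{CAT}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Random groups at density less than $1/3$ are $\CAT(-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that at every density $d<1/3$, a random group in Gromov's model acts properly and cocompactly on a $\CAT(-1)$ simplicial complex with high probability. Actions of this kind were known on $\CAT(-1)$ spaces for $d<1/12$ and on $\CAT(0)$ spaces for $d<1/6$. The new range contains the densities $1/4<d<1/3$, where the group has property~(T) and cannot be cubulated.

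The theorem follows from a deterministic criterion, which turns an isoperimetric inequality for non-planar 2-complexes into a metric of negative curvature. The space is assembled from hyperbolic orthoschemes, one for each chain of subcomplexes of the Cayley complex that are closed for a Hrushovski predimension.
\end{abstract}
\tableofcontents

\section{Introduction}

\paragraph{Random groups.}
We work in the density model of Gromov \cite[9.B]{Gro93}, for which \cite{Oll05} is a general reference.

\begin{defi}
Let $m\geq2$ and $0<d<1$. The random group $G_\ell(m,d)$ is presented by $m$ generators and $\lfloor(2m-1)^{d\ell}\rfloor$ relators, drawn independently and uniformly among the cyclically reduced words of length $\ell$. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$.
\end{defi}

For $d<1/2$, the group $G_\ell(m,d)$ is a.a.s.\ infinite, torsion-free and hyperbolic \cite{Gro93,Oll04,Oll05}.

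\paragraph{Curvature of random groups.}
Call an action \emph{geometric} if it is isometric, proper and cocompact. Gromov asked whether every hyperbolic group acts geometrically on a $\CAT(-1)$ space \cite{Gro93}. A recent preprint \cite{OAI26} gives a hyperbolic group with no geometric action even on a proper $\CAT(0)$ space. The question remains for typical hyperbolic groups.

Brown \cite{Bro16} showed by small cancellation that random groups act geometrically on $\CAT(-1)$ 2-complexes when $d<1/12$. Ollivier and Wise \cite{OW11} obtained geometric actions on $\CAT(0)$ cube complexes when $d<1/6$. Actions on cube complexes with unbounded orbits were then found at higher densities by Mackay--Przytycki \cite{MP15} and Montee \cite{Mon21}, and for all $d<1/4$ by Ashcroft \cite{Ash22}. Cubical methods must stop there, since Oppenheim \cite{Opp26} proved property~(T) for $d>1/4$. Our main result passes this threshold.

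\begin{thm}\label{main}
Let $m\geq2$ and $d<1/3$. A.a.s.\ $G_\ell(m,d)$ acts geometrically on a locally finite, piecewise hyperbolic $\CAT(-1)$ simplicial complex of dimension $O(\ell^{5/4})$.
\end{thm}

\begin{cor}\label{kazhdan}
If $1/4<d<1/3$, then a.a.s.\ $G_\ell(m,d)$ is the fundamental group of a finite locally $\CAT(-1)$ complex, although each of its actions on a $\CAT(0)$ cube complex has a fixed point.
\end{cor}

We do not settle the range $1/3\leq d<1/2$. Remark~\ref{limit} shows which step fails there.

\paragraph{Isoperimetric inequalities for 2-complexes.}
Write $|W|$ for the number of faces of a 2-complex $W$ and $|W^{(1)}|$ for its number of edges. Building on \cite{Oll04} and on work of Gruber and Mackay \cite{GM21}, Tsai \cite{Tsa22} proved that a.a.s.\ the reduced van Kampen 2-complexes of bounded complexity, planar or not, satisfy $|W^{(1)}|\geq(1-d-\varepsilon)\ell|W|$. We show that an inequality of this type produces negative curvature once its constant exceeds $2/3$.

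\begin{thm}\label{criterion}
For all $\beta>2/3$ and $C\geq1$ there is $\nu$ with the following property. Let $\ell\geq1$, and let $X$ be a locally finite, simply connected combinatorial 2-complex whose faces have boundary length at most $\ell$. Suppose that:
\begin{enumerate}[(a)]
\item $|W^{(1)}|\geq\beta\ell|W|$ for every subcomplex $W$ with at most $\nu\ell^{5/4}$ edges;
\item every closed edge path $\gamma$ is, modulo $2$, the boundary of a sum of at most $C|\gamma|/\ell$ faces;
\item the graph $X^{(1)}$ is $C\ell$-hyperbolic.
\end{enumerate}
Then every group acting properly and cocompactly on $X$ by automorphisms acts geometrically on a locally finite, piecewise hyperbolic $\CAT(-1)$ simplicial complex of dimension at most $\nu\ell^{5/4}$.
\end{thm}

\paragraph{The construction.}
Give a finite subcomplex $W$ the value $\delta(W)=t|W^{(1)}|-\ell|W|$, with $t$ a little less than $3/2$. A connected subcomplex is \emph{closed} if enlarging it increases $\delta$. Our space is the order complex of the closed subcomplexes with $\delta\leq M$, for a suitable cutoff $M$, and each simplex is made a hyperbolic orthoscheme. The inequality $t\leq3/2$ gives closed subcomplexes the Helly property. We verify the link condition by deforming the metric: the first variation of the length of a closed geodesic is a combination of areas of plane convex bodies, and we can control its sign.

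The function $\delta$ and its closed sets are modelled on Hrushovski's predimension and self-sufficient sets \cite{Hru93}. Euclidean orthoscheme complexes of posets are due to Brady and McCammond \cite{BM10}. They are $\CAT(0)$ for modular lattices \cite{HKS16,CCHO20}, but our posets are not modular. As in \cite{BM10,HKS16}, we rely on Bowditch's results on short loops \cite{Bow95}. Standard facts on metric complexes, cones and joins are taken from \cite[I.5, I.7, II.3--II.5]{BH99}.

Sections \ref{sec closed}--\ref{sec links} prove Theorem~\ref{criterion}, and Section~\ref{sec random} applies it to random groups.

\section{Closed subcomplexes}\label{sec closed}

Until the end of Section~\ref{sec links}, the complex $X$ is as in Theorem~\ref{criterion}. Distances in $X$ are measured in $X^{(1)}$.

\paragraph{Constants.}
We may assume $\beta\leq1$. Fix a rational number $t_0\in(1/\beta,3/2)$, with denominator $n$, and put $\eta=t_0-1/\beta$. The constants implied by $O(\cdot)$ depend only on $\beta$, $C$ and $t_0$. Let $K$ be an integer that is large in terms of these constants, and put
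\[M=\lceil K\ell^{5/4}\rceil,\qquad \nu=2K^3.\]
Thus (a) applies to subcomplexes with at most $K^2M$ edges. Since $\ell\leq M^{4/5}$,
\begin{equation}\label{scales}
\ell(\log M)^2/M\longrightarrow0\quad\text{as }K\to\infty,\text{ uniformly in }\ell.
\end{equation}

\subsection{Predimension and the Helly property}

For $t\in[t_0,3/2]$ put $\delta_t(W)=t|W^{(1)}|-\ell|W|$. We omit $t$ when it is fixed. Clearly $\delta(W\cup W')+\delta(W\cap W')=\delta(W)+\delta(W')$. If $W$ has at most $K^2M$ edges, then
\begin{equation}\label{coercive}
\eta|W^{(1)}|\leq\delta(W)\leq\tfrac32|W^{(1)}|.
\end{equation}

\begin{defi}
A non-empty connected subcomplex $A$ with at most $KM$ edges is \emph{$t$-closed} if $\delta_t(W)>\delta_t(A)$ for every connected subcomplex $W\supsetneq A$ with at most $K^2M$ edges.
\end{defi}

By \eqref{coercive}, vertices are closed, and it suffices to test the subcomplexes $W$ with at most $2KM/\eta$ edges. Being $t$-closed is an open condition on $t$, and it persists when $t$ increases. If $A$ is closed and $W$ is any subcomplex with $O(KM)$ edges, then
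\begin{equation}\label{trace}
\delta(W)\geq\delta(W\cap A),\quad\text{strictly if $W$ has an edge or a face outside $A$.}
\end{equation}
Indeed, the difference equals $\delta(W\cup A)-\delta(A)$. The definition applies to the component of $W\cup A$ containing $A$, and \eqref{coercive} applies to the other components.

\begin{lem}\label{count}
Let $A_1,\dots,A_j$ be closed. Let $\gamma$ be a closed edge path of length $O(KM)$ with at most $b$ edges outside $\bigcup A_i$. Take a set of faces bounding $\gamma$ as in (b), and let $F$ consist of those that lie in no $A_i$.
\begin{enumerate}[(i)]
\item If $j=3$ and $b=0$, then $F$ is empty.
\item If $j=2$, then $\ell|F|\leq3b$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $k=|F|>0$. The faces of $F$ span a subcomplex $W$ with $e\leq\ell k=O(KM)$ edges. Let $e_i$ of these edges lie in $A_i$. By \eqref{trace} we have $te_i<te-\ell k$, so $e_i<e-\frac23\ell k$. An edge of $W$ outside $\gamma\cup\bigcup A_i$ occurs an even number of times in the boundaries of the faces of $F$, hence at least twice. Therefore
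\[\ell k\geq2e-b-\sum e_i>(2-j)e-b+\tfrac{2j}3\ell k.\]
In case (i) this says $e>\ell k$, which is false. In case (ii) it says $\ell k<3b$.
\end{proof}

\begin{prop}\label{helly}
\begin{enumerate}[(i)]
\item If closed subcomplexes meet pairwise, then their intersection is non-empty and closed.
\item Every non-empty connected subcomplex $W$ with $O(M)$ edges lies in a smallest closed subcomplex $\cl W$, and $\delta(\cl W)\leq\delta(W)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Apply Lemma~\ref{count}(i) to embedded cycles. It shows that a union of at most three closed subcomplexes has trivial first homology modulo $2$.

Suppose that $A_1$ meets $A_2$. By Mayer--Vietoris, $A_1\cap A_2$ is connected. If $W\supsetneq A_1\cap A_2$ is connected and has $O(KM)$ edges, then \eqref{trace} gives $\delta(W)\geq\delta(W\cap A_1)\geq\delta(A_1\cap A_2)$, and one of the inequalities is strict. So $A_1\cap A_2$ is closed.

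If $A_3$ meets both $A_1$ and $A_2$, then $(A_1\cup A_2)\cap A_3$ is connected, again by Mayer--Vietoris. Hence $A_1\cap A_3$ meets $A_2\cap A_3$. The statement for any family follows by induction, as closed subcomplexes are finite.

(ii) Among the connected subcomplexes containing $W$ with at most $K^2M$ edges, take a maximal one that minimizes $\delta$. By \eqref{coercive} it has $O(M)$ edges, so it is closed. The intersection of all closed subcomplexes containing $W$ is closed by (i), and its value of $\delta$ is no larger.
\end{proof}

For vertices $x,v$ at distance $O(M)$, let $\cl\{x,v\}$ be the smallest closed subcomplex containing both, and put $\rho(x,v)=\delta(\cl\{x,v\})$. Applying (ii) to a geodesic gives
\begin{equation}\label{rho}
\rho(x,v)\leq\tfrac32\dist(x,v).
\end{equation}

\subsection{Two estimates at large scale}

\begin{lem}\label{parallel}
Let $r\leq M$. Suppose that two closed subcomplexes $U,U'$ are joined by edge paths $\alpha,\alpha'$ of length at most $r$, with $\dist(\alpha,\alpha')>6r$. Then $U$ meets $U'$.
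\end{lem}

\begin{proof}
Complete $\alpha$ and $\alpha'$ to a closed path by embedded paths in $U$ and $U'$. Lemma~\ref{count}(ii) gives a set $F$ of faces, spanning a subcomplex $W$ with at most $6r$ edges, such that $\partial F+\alpha+\alpha'$ is supported in $U\cup U'$. The component of $W\cup\alpha$ that contains $\alpha$ misses $\alpha'$. If $F_1$ is its set of faces, then $\partial F_1+\alpha$ is a 1-chain modulo $2$ in $U\cup U'$. Its boundary is the sum of a vertex of $U$ and a vertex of $U'$. Hence $U\cup U'$ is connected.
\end{proof}

\begin{lem}\label{corank}
Let $U\subset A$ be closed, with $|A^{(1)}|=O(M)$. If some vertex of $A$ is at distance at least $r>0$ from $U$, then
\[\delta(A)-\delta(U)\geq\eta r/2-O(\ell M/r).\]
\end{lem}

\begin{proof}
For an integer $0\leq j\leq r/2$, let $A_j$ be the full subcomplex of $A$ on the vertices joined to $U$ by a path in $A$ of length at most $j$. Let $B_j$ be spanned by the edges of $A$ outside $A_j$ and the faces of $A$ having only such edges. Then $\delta(A_j)\geq\delta(U)$ and $\delta(B_j)\geq\eta r/2$.

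A given face lies outside $A_j\cup B_j$ for at most $\ell$ values of $j$. For some $j$, the number $k$ of faces outside $A_j\cup B_j$ is therefore at most $2\ell|A|/r=O(M/r)$. Conclude with $\delta(A)=\delta(A_j)+\delta(B_j)-\ell k$.
\end{proof}

\section{Spherical orthoscheme complexes}\label{sec ortho}

This section introduces the spherical complexes that will appear as links, and a method for showing that they are $\CAT(1)$.

\subsection{Intervals and lower complexes}

Consider a finite set of \emph{cells} $\sigma$ with real weights $w(\sigma)$, and put $\delta(U)=\sum_{\sigma\in U}w(\sigma)$. For the cells of $X$, the weights $0$, $t$ and $-\ell$ on vertices, edges and faces give $\delta_t$.

Let $\mathcal L$ be a family of sets of cells on which $\delta$ is strictly increasing. Suppose that it has a largest element $A$, and put $a=\delta(A)$. Let $p$ either belong to $(a,\infty]$, or be a real number less than all values of $\delta$ on $\mathcal L$. Put $\kappa=1/(p-a)$. For a function $\psi$ on $A$ define
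\[T(\psi)=\sum_\sigma w(\sigma)\psi(\sigma),\qquad h_\sigma(\psi)=\psi(\sigma)+\kappa T(\psi),\]
\[\langle\psi,\psi'\rangle=\sum_\sigma w(\sigma)h_\sigma(\psi)\psi'(\sigma),\qquad Q(\psi)=\langle\psi,\psi\rangle.\]

Let $u_U$ be the indicator function of $A\setminus U$. A chain $U_0\subsetneq\dots\subsetneq U_k\subsetneq U_{k+1}=A$ in $\mathcal L$ spans the cone of functions $\psi=\sum_{i\leq k}s_iu_{U_i}$ with $s_i\geq0$. Such a function vanishes on $U_0$ and has a constant value $y_j$ on each \emph{block} $U_{j+1}\setminus U_j$. In terms of the \emph{masses} $\mu_j=\delta(U_{j+1})-\delta(U_j)>0$,
\begin{equation}\label{form}
Q(\psi)=\sum\mu_jy_j^2+\kappa\Big(\sum\mu_jy_j\Big)^2.
\end{equation}
This form is positive definite because $1+\kappa\sum\mu_j>0$. When all $s_i$ are positive, the $U_i$ are the sublevel sets of $\psi$. We then call them the \emph{chain} of $\psi$, and call $U_0$ its \emph{core}.

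The union of these Euclidean cones, with its length metric, is the cone over a piecewise spherical complex $S(\mathcal L,p)=\{Q=1\}$. If $U\subset U'$ have $\delta$-values $s<s'<a$, then $\langle u_U,u_{U'}\rangle=(a-s')(1+\kappa(a-s))>0$. So the edge $UU'$ has length less than $\pi/2$, and
\begin{equation}\label{edge}
\cos^2|UU'|=\frac{(a-s')(p-s)}{(a-s)(p-s')},
\end{equation}
where the factors containing $p$ are omitted if $p=\infty$. We use two kinds of families.

\paragraph{Intervals.}
Let $\mathcal D$ be a family stable under union and intersection, with least element $P$ and largest element $A\neq P$. Call $U\in\mathcal D$ \emph{closed} if $\delta(W)>\delta(U)$ for all $W\supsetneq U$ in $\mathcal D$, and assume that $P$ is closed. As in Section~\ref{sec closed}, inequality \eqref{trace} holds, closed sets are stable under intersection, and each $W\in\mathcal D$ has a closure with $\delta(\cl W)\leq\delta(W)$. Write $U\vee E=\cl(U\cup E)$. For closed sets $U'\subset U$ and $E$, considering the union and the intersection of $U$ and $U'\vee E$ gives
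\begin{equation}\label{submodular}
\delta(U\vee E)-\delta(U'\vee E)\leq\delta(U)-\delta(U').
\end{equation}

The \emph{interval} $I(P,A)$ is $S(\mathcal L,\delta(P))$, where $\mathcal L$ consists of the closed sets other than $P$. In an interval we only consider the cells of $A\setminus P$. The function $\sigma\mapsto h_\sigma(\psi)$ is then $\psi$ minus its weighted mean, and
\begin{equation}\label{variance}
Q(\psi)=\min_{c\in\mathbb R}\sum_{\sigma\in A\setminus P}w(\sigma)(\psi(\sigma)-c)^2.
\end{equation}
Let $\widehat I$ be the space of all functions $\psi$ on $A\setminus P$ such that every set $P\cup\{\psi\leq y\}$ is closed, with the form $\sum w\psi^2$. It is the product of the line of constants and the cone over $I(P,A)$, which is realized by the functions of mean zero.

If $U\subsetneq U'$ are closed, then $\{W\in\mathcal D:U\subset W\subset U'\}$ defines an interval $I(U,U')$. By \eqref{trace}, its closed sets are the closed sets of $\mathcal D$ between $U$ and $U'$.

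If $P\subsetneq A$ are closed subcomplexes of $X$ with $O(M)$ edges, we take for $\mathcal D$ the unions of closed subcomplexes lying between them. By Proposition~\ref{helly}, the two meanings of ``closed'' agree on $\mathcal D$.

\paragraph{Lower complexes.}
Let $A\subset X$ be $t$-closed with at most $M/\eta$ edges, and let $p\in(\delta_t(A),\infty]$. The \emph{lower complex} $D_t(A,p)$ is $S(\mathcal L,p)$, where $\mathcal L$ consists of all the $t$-closed subcomplexes of $A$. Here $\kappa\geq0$, and $T>0$ at every point.

\begin{lem}\label{join}
In $I(P,A)$, respectively $D(A,p)$, the link of the simplex $U_0\subsetneq\dots\subsetneq U_k$ is the spherical join of the intervals $I(U_j,U_{j+1})$, $0\leq j\leq k$, and of $I(P,U_0)$, respectively $D(U_0,p)$.
\end{lem}

\begin{proof}
A tangent vector to the cone, at a point with this chain, is a function $\xi$ on $A$. It decomposes uniquely as
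\begin{equation}\label{decomposition}
\xi=\xi_{\rm flat}+\xi_{\rm low}+\sum_j\xi_j.
\end{equation}
Here $\xi_{\rm flat}$ lies in the span of the $u_{U_i}$. The term $\xi_j$ is supported on the $j$-th block and has mean zero, so it ranges over the cone on $I(U_j,U_{j+1})$. The term $\xi_{\rm low}$ equals $\zeta=\xi|_{U_0}$ on $U_0$, and elsewhere it is the constant for which $h_\sigma(\xi_{\rm low})=0$ off $U_0$. These terms are pairwise orthogonal. Moreover
\begin{equation}\label{low}
T(\xi_{\rm low})=\frac{T(\zeta)}{1+\kappa(a-\delta(U_0))},\qquad\kappa T(\xi_{\rm low})=\frac{T(\zeta)}{p-\delta(U_0)}.
\end{equation}
Hence $Q(\xi_{\rm low})$, and $h_\sigma(\xi_{\rm low})$ for $\sigma\in U_0$, equal the same quantities for $\zeta$ in $I(P,U_0)$ or $D(U_0,p)$.
\end{proof}

\subsection{Convexity along geodesics}

Call a continuous function $g$ of a real variable \emph{1-convex} if $g''+g\geq0$ as a distribution. By Sturm comparison, such a function dominates any of its tangent sinusoids up to distance $\pi$ from the point of tangency. If it vanishes at both ends of an interval shorter than $\pi$, then it is non-positive inside.

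For a periodic function put $\Area(g)=\frac12\int(g^2-g'^2)$, the integral being over the given period. A $2\pi$-periodic 1-convex function is the support function of a compact convex subset of the plane, and $\Area(g)$ is the area of that set. On these functions $\Area$ is thus non-negative, monotone, and unchanged by adding a linear form.

A local geodesic in a finite spherical complex is locally a finite concatenation of arcs of simplices. We parametrize it by arc length.

\begin{lem}\label{convex}
Let $\gamma$ be a local geodesic in an interval or in a lower complex. Then each $h_\sigma\circ\gamma$ is 1-convex.

In a lower complex, $T\circ\gamma$ is also 1-convex. At a corner of this function, the components $\xi_{\rm low}$ of the forward and backward tangent vectors are non-zero, and their directions are at distance at least $\pi$ in $D(U_0,p)$.
\end{lem}

\begin{proof}
On an arc of a simplex these functions satisfy $g''+g=0$. At a breakpoint, let $\xi^+$ and $\xi^-$ be the forward and backward tangent vectors. We must show that $h_\sigma(\xi^+)+h_\sigma(\xi^-)\geq0$, and likewise for $T$.

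The broken line with directions $\xi^\pm$ is a geodesic of the tangent cone. It therefore projects to a geodesic of constant speed in each factor of \eqref{decomposition}. The flat components cancel. In a lower complex $\zeta^\pm\geq0$, so the low components contribute non-negatively by \eqref{low}. Since $T(\xi_j^\pm)=0$, the assertions about $T$ follow.

It remains to treat an interval factor. Let $\xi^\pm\in\widehat I$ have mean zero, and suppose that the broken segment from $\xi^-$ through $0$ to $\xi^+$ is a geodesic with midpoint $0$. Assume that $\xi^+(\sigma)+\xi^-(\sigma)=2y<0$. For $s\in[-1,1]$ put $\psi_s=|s|\xi^\pm+cs$, the sign being that of $s$, and choose the constant $c$ so that $\psi_s(\sigma)=|s|y$. This path is a geodesic of the product $\widehat I$.

Let $E$ be the smallest closed set containing $\sigma$. Modify $\psi_s$ by replacing each sublevel set of level at least $y$ by its join with $E$. We get a continuous, piecewise linear path with the same endpoints. The squared speed of either path is $\sum\mu_j\dot y_j^2$. The blocks below level $y$ are unchanged, and the new block at level $y$ does not move. The blocks above level $y$ do not gain mass, by \eqref{submodular}.

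For $0<|s|<1$, the block containing $\sigma$ moves at speed $|y|$. It loses mass, because the set below it grows and the set above it does not. So the new path is shorter, a contradiction.
\end{proof}

\subsection{Deforming the metric}

For a compact, locally $\CAT(1)$ space $S$, let $\sys S$ be the minimum of $2\pi$ and the lengths of its closed local geodesics. We use the following results of Bowditch \cite[\S3.1]{Bow95}; for the first, see also \cite[II.4.16]{BH99}.
\begin{itemize}
\item[(B1)] $S$ is $\CAT(1)$ if and only if $\sys S=2\pi$. Otherwise it contains an isometrically embedded circle of length $\sys S$, which we call a \emph{systole}.
\item[(B2)] A loop shorter than $\sys S$ can be contracted without increasing its length.
\item[(B3)] A closed local geodesic cannot be contracted through loops shorter than $2\pi$.
\end{itemize}

A \emph{deformation} is a family $S_\tau$, $\tau_0\leq\tau\leq\tau_1$, of one of two kinds:
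\begin{itemize}
\item the intervals of a fixed family $\mathcal D$, for the weights $w+\tau$;
\item the lower complexes $D_\tau(A,p_\tau)$, where $\kappa\geq0$ is a smooth function of $\tau$.
\end{itemize}
The family of closed sets grows with $\tau$. It changes finitely many times, and it is constant to the left of each parameter.

Let $\gamma$ be a closed geodesic of $S_\tau$, at a parameter where this family is locally constant. The radial projection of $\gamma$ to a nearby complex has length
\[\int\frac{\big(Q(\gamma)Q(\gamma')-\langle\gamma,\gamma'\rangle^2\big)^{1/2}}{Q(\gamma)}.\]
The derivative of this length with respect to $\tau$ is
\begin{equation}\label{variation}
\dot L(\gamma)=\frac12\int\big(\dot Q(\gamma')-\dot Q(\gamma)\big).
\end{equation}

\begin{lem}\label{deform}
Let $S_\tau$ be a deformation by locally $\CAT(1)$ complexes, with $S_{\tau_1}$ $\CAT(1)$. Suppose that, whenever $S_{\tau_*}$ is $\CAT(1)$, there is a constant $B\geq0$ such that
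\[\dot L(\gamma)\leq B(2\pi-|\gamma|)\]
for all $\tau<\tau_*$ close to $\tau_*$ and all systoles $\gamma$ of $S_\tau$. Then every $S_\tau$ is $\CAT(1)$.
\end{lem}

\begin{proof}
\emph{Step 1: the closed sets do not change.} On a range of parameters where this holds, nearby complexes are $\lambda$-bi-Lipschitz with $\lambda$ close to $1$. Let $\gamma$ be a systole of $S_\tau$ with $\lambda^2|\gamma|<2\pi$. Then $\sys S_{\tau'}$ is at most the length of $\gamma$ in $S_{\tau'}$. Otherwise (B2) in $S_{\tau'}$ would give a contraction that contradicts (B3) in $S_\tau$.

It follows that $f(\tau)=2\pi-\sys S_\tau$ is continuous. It also follows that, where $f>0$, its lower right derivative is at least $-\dot L(\gamma)$. If $f$ were positive just before a zero $\tau_*$, then $e^{B\tau}f(\tau)$ would be non-decreasing there, which is absurd. So the $\CAT(1)$ property passes to all smaller parameters of the range.

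\emph{Step 2: the closed sets change.} Suppose that $S_{\tau'}$ is $\CAT(1)$ for all $\tau'>\tau$. We show that $S_\tau$ is too. Its cone is a subcomplex of the cone over $S_{\tau'}$.

If $U$ is closed for all $\tau'>\tau$, then letting $\tau'\to\tau$ shows that $\delta_\tau(\cl_\tau U)=\delta_\tau(U)$. The assignment $u_U\mapsto u_{\cl_\tau U}$ extends linearly to a retraction of the larger cone onto the smaller one. It keeps the values $y_j$, and replaces the masses $\mu_j'$ at $\tau'$ by their limits $\mu_j\geq0$. As $\tau'\to\tau$ we have $\mu_j\leq(1+o(1))\mu_j'$, and
\[\Big(\sum(\mu_j-\mu_j')y_j\Big)^2\leq\sum\frac{(\mu_j-\mu_j')^2}{\mu_j'}\cdot\sum\mu_j'y_j^2=o(1)\sum\mu_j'y_j^2.\]
By \eqref{variance} for intervals and \eqref{form} for lower complexes, the retraction is $(1+o(1))$-Lipschitz. So is the inclusion.

The metric of the cone over $S_\tau$ is therefore a limit of restrictions of $\CAT(0)$ metrics. It satisfies the four-point condition, so it is $\CAT(0)$ \cite[II.1.11]{BH99}. Hence $S_\tau$ is $\CAT(1)$.
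\end{proof}

\begin{prop}\label{intervals}
Every interval is $\CAT(1)$.
\end{prop}

\begin{proof}
We use induction on the size of $\mathcal D$, and deform the weights to $w+\tau$ with $\tau\geq0$. All these intervals are locally $\CAT(1)$, by Lemma~\ref{join} and the induction hypothesis.

For large $\tau$ the weights are positive, so every member of $\mathcal D$ is closed. As $\mathcal D$ is stable under union and intersection, $\widehat I$ is then cut out of a Euclidean space by inequalities of the form $\psi(\sigma)\leq\psi(\sigma')$. It is convex, and the interval is $\CAT(1)$.

By \eqref{variance} we have $\dot Q=\sum_\sigma h_\sigma^2$, so $\dot L(\gamma)=-\sum_\sigma\Area(h_\sigma\circ\gamma)$. Let $\gamma$ be a systole. The function $g=h_\sigma\circ\gamma$ is 1-convex, so its integral and its maximum are non-negative. At a point where it is maximal, insert a constant piece of length $2\pi-|\gamma|$. The result is 1-convex and $2\pi$-periodic, whence
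\[\Area(g)+\tfrac12(2\pi-|\gamma|)(\max g)^2\geq0.\]
The functions $h_\sigma$ are uniformly bounded on $S_\tau$ for $\tau<\tau_*$ close to $\tau_*$. So Lemma~\ref{deform} applies.
\end{proof}

\section{The link condition}\label{sec links}

We now treat the two halves of a vertex link and then prove Theorem~\ref{criterion}.

\subsection{Upper complexes}

In this subsection $t=t_0$, so that $\delta$ takes values in $\frac1n\mathbb Z$. Put $q=M+\frac1n$, and let $P$ be closed with $\delta(P)\leq M$. Consider all closed $U\supsetneq P$ with $\delta(U)\leq M$, together with a formal largest element of value $q$. Formula \eqref{edge}, with $a=q$ and $p=\delta(P)$, defines the \emph{upper complex} $J(P)$.

The union of all these subcomplexes $U$ may be far too large for (a) to apply. So we work with finitely many of them at a time.

\begin{prop}\label{upper}
The complex $J(P)$ is $\CAT(1)$.
\end{prop}

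\begin{proof}
Let $Z\supset P$ be closed with $O(M)$ edges. Let $J_Z\subset J(P)$ be spanned by the vertices $U\subset Z$, and let $\mathcal D_Z$ be the family of unions of closed subcomplexes between $P$ and $Z$. Adjoin to $\mathcal D_Z$ a largest element $Z\cup\{*\}$, where the new cell has weight $q-\delta(Z)$. The resulting interval is $J_Z$. So the cone over $J_Z$ is $\CAT(0)$.

We claim that, for $Z\subset Z'$, the cone over $J_Z$ embeds isometrically in the cone over $J_{Z'}$. Glue $k>nq$ copies of $Z'$ along $Z$. Consider the sets $W$ whose trace $W_j$ on each copy belongs to $\mathcal D_{Z'}$, and again adjoin a largest element of value $q$. We have
\[\delta(W)=\delta(W\cap Z)+\sum_{j=1}^k\big(\delta(W_j)-\delta(W_j\cap Z)\big).\]
By \eqref{trace}, the $j$-th term of the sum is at least $1/n$ unless $W_j\subset Z$. In particular $\delta(W)\geq\delta(W_1)$, so the closed sets of the first copy with $\delta<q$ remain closed. We obtain an interval $I\supset J_{Z'}$.

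The symmetric group permutes the copies. By the same formula, an invariant closed set with $\delta<q$ lies in $Z$. Hence the cone over $J_Z$ is the fixed set of a group of isometries of the $\CAT(0)$ cone over $I$, and so it is convex there. Since $J_Z\subset J_{Z'}\subset I$, the claim follows.

By Proposition~\ref{helly}(ii), any four points of the cone over $J(P)$ lie in the cone over some $J_Z$. Distances measured there do not depend on $Z$, as we see by comparing with the smallest possible $Z$. They define a metric that satisfies the $\CAT(0)$ four-point condition. This metric is at least the length metric of the whole cone. It is also at most the Euclidean metric on the cone over each simplex, hence at most the length metric. So the cone over $J(P)$ is $\CAT(0)$.
\end{proof}

\subsection{Lower complexes with \texorpdfstring{$p=\infty$}{p infinite}}

\begin{prop}\label{infinite}
For $t\in[t_0,3/2]$, every lower complex $D_t(A,\infty)$ is $\CAT(1)$.
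\end{prop}

\begin{proof}
We use induction on the number of cells of $A$. The complex is locally $\CAT(1)$ by Lemma~\ref{join} and Proposition~\ref{intervals}. Suppose that it has a closed geodesic $\theta\mapsto\psi_\theta$ of length less than $2\pi$. As $\kappa=0$, every function $\theta\mapsto\psi_\theta(\sigma)$ is 1-convex.

For a closed $U\subset A$, let $g_U(\theta)$ be the minimum of $\psi_\theta$ on $U$. This function is 1-convex wherever it is positive. Indeed, suppose $g_U(\theta_0)>0$, and let $U_j$ be the last set of the chain of $\psi_{\theta_0}$ that misses $U$. By the Helly property, some vertex $v\in U$ lies in every closed subcomplex of $A$ that contains $U_j$ and meets $U$. Then $g_U(\theta)=\psi_\theta(v)$ for $\theta$ near $\theta_0$.

Choose a minimal closed $U\subset A$ that meets the core of every $\psi_\theta$. We claim that it lies in every core. If not, take a time $\theta_0$ near which the chain is constant, and at which $U$ is not contained in the core. Let $U_j$ be the last set of that chain not containing $U$. Then $U'=U\cap U_j$ is closed and smaller than $U$.

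Near $\theta_0$, the functions $\psi_\theta(\sigma)$ with $\sigma\in U\setminus U'$ all equal the same positive sinusoid. They are therefore all positive on a common open interval of length $\pi$. On this interval the core must meet $U'$, so $g_{U'}=0$ there. The rest of the period is shorter than $\pi$, so $g_{U'}$ vanishes identically. This contradicts the minimality of $U$.

So some vertex $v$ lies in every core. The function $T(\psi_\theta)$ is positive and piecewise sinusoidal, so it has a corner. At that time, Lemma~\ref{convex} gives two points of $D(U_0,\infty)$ at distance at least $\pi$. Both vanish at $v$. Each of them thus lies in a simplex having $\{v\}$ as a vertex, at distance less than $\pi/2$ from that vertex. This is a contradiction.
\end{proof}

\subsection{Flat planes}

To reach finite values of $p$ we will deform the metric again. The cases that matter are circles of length exactly $2\pi$. In this subsection we suppose that $D_t(A,p)$ is $\CAT(1)$ and contains an isometrically embedded circle $\gamma$ of length $2\pi$. The cone over $\gamma$ is a convex Euclidean plane $\Pi$.

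\begin{lem}\label{busemann}
For every vertex $v$ of $A$ there is a linear form $\lambda_v$ on $\Pi$ such that
\[T(\psi)-2\rho(x,v)\,\psi(v)\leq\lambda_v(\psi)\]
for all $\psi\in\gamma$ and all vertices $x$ of the core of $\psi$.
\end{lem}

\begin{proof}
Put $u=u_{\{v\}}$, so that $|u|^2=a(1+\kappa a)$. The function
\[b(\psi)=\lim_{s\to\infty}\big(s|u|-\dist(\psi,su)\big)\]
is minus a Busemann function of the $\CAT(0)$ cone. It is 1-Lipschitz, concave and positively homogeneous. On $\Pi$ it is therefore bounded above by a linear form. With $y=\psi(v)$ and $\rho=\rho(x,v)$, it suffices to prove
\begin{equation}\label{lowerb}
|u|\,b(\psi)\geq(1+\kappa a)\big(T(\psi)-2\rho y\big).
\end{equation}

For $0\leq s\leq y$, define $\psi_s$ from $\psi+su_{\{x\}}$ by joining each sublevel set of level at least $y-s$ with $\cl\{x,v\}$. Then $\psi_0=\psi$ and $\psi_y(v)=0$. For $0<s<y$ the core is $\{x\}$, so the blocks have total mass $a$. They all rise at speed $1$, except the block at level $y-s$, which falls at speed $1$. The mass $\mu$ of this block is at most $\rho$, by \eqref{submodular}.

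Thus $\frac{d}{ds}T(\psi_s)=a-2\mu\geq a-2\rho$, and the squared speed of the path is $a+\kappa(a-2\mu)^2\leq|u|^2$. Finally, $\psi_y$ and $u$ lie in the cone over a common simplex. So
\[|u|\,b(\psi_y)\geq\langle\psi_y,u\rangle=(1+\kappa a)T(\psi_y)\geq(1+\kappa a)\big(T(\psi)+ay-2\rho y\big).\]
Since $b(\psi)\geq b(\psi_y)-y|u|$, this proves \eqref{lowerb}.
\end{proof}

Let $\Delta$ be the maximum of $\rho(x,v)$ over the vertices of $A$. Then $\Delta\leq a$. Also $\Delta>0$ by Lemma~\ref{busemann}, as no linear form is positive on all of $\gamma$. Put
\[\Delta_0=\frac{3/2-t_0}{40}\cdot\frac M{\log M}.\]

\begin{lem}\label{short}
We have $\Delta\leq\Delta_0$.
\end{lem}

\begin{proof}
Suppose $\Delta>\Delta_0$. The complex $A$ has $O(M)$ vertices. By (c) and Gromov's tree approximation \cite[Chapter 2, Theorem 12]{GH90}, there is a continuous map $\Phi$ from $A^{(1)}$ onto a finite metric tree that changes distances by at most $R=O(\ell\log M)$. We take $R\geq2$, and write $\Phi(U)$ for $\Phi(U^{(1)})$. By \eqref{scales}, $R/\Delta_0$ is as small as we wish.

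For a point $z$ of the tree, let $\Theta_z$ be the set of $\psi\in\gamma$ whose core has $z$ in its image. We claim that some linear form on $\Pi$ is positive on $\Theta_z$.

By \eqref{rho}, there is a vertex $x_\infty$ of $A$ with $\dist(z,\Phi(x_\infty))\geq\Delta_0/3-R$. Let $z'$ be the point at distance $20R$ from $z$ in the direction of $\Phi(x_\infty)$. Consider the closed subcomplexes of $A$ whose image contains both $z$ and $z'$. They meet pairwise, by Lemma~\ref{parallel} with $r=2R$. So they have a common vertex $v$.

One of them has $O(R)$ edges. To obtain it, take a path of length $O(R)$ in $X$ that contains preimages of $z$ and $z'$, and intersect its closure with $A$. Hence the core of each $\psi\in\Theta_z$ has a vertex $x$ with $\rho(x,v)=O(R)$.

Let $\psi\in\Theta_z$. If $\psi(v)=0$, then $\lambda_v(\psi)\geq T(\psi)>0$. Otherwise, let $U$ be the last set of its chain that misses $v$. The image of $U$ contains $z$ but not $z'$, so $\dist(x_\infty,U)\geq\Delta_0/4$. Lemma~\ref{corank} gives
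\[a-\delta(U)\geq\eta\Delta_0/8-O(\ell\log M)>2\rho(x,v).\]
As $T(\psi)\geq(a-\delta(U))\psi(v)$, we get $\lambda_v(\psi)>0$ again. This proves the claim.

The set $\Sigma=\{(\psi,z):\psi\in\Theta_z\}$ is compact. So a form that is positive on $\Theta_z$ is also positive on $\Theta_{z''}$ for all $z''$ near $z$. By a partition of unity, there is a continuous map $N$ from the tree to $\Pi$ such that $N(z)$ has positive scalar product with $\psi$ whenever $(\psi,z)\in\Sigma$.

Cores are connected, and at each of the finitely many points of $\gamma$ where the core changes, it contains the neighbouring cores. So $\Sigma$ contains a loop whose first coordinate goes once around $\gamma$. The image under $N$ of its second coordinate then winds once around the origin. But this second coordinate is a loop in a tree. It contracts inside its own image, where $N$ does not vanish. This is a contradiction.
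\end{proof}

\subsection{Lower complexes with finite \texorpdfstring{$p$}{p}}

\begin{prop}\label{lower}
Let $D_t(A,p)$ be a lower complex with $p\geq M$ and
\begin{equation}\label{region}
\log(1+M\kappa)\leq\frac{M(3/2-t)}{20\Delta_0}.
\end{equation}
Then it is $\CAT(1)$.
\end{prop}

\begin{proof}
We use induction on the number of cells of $A$. Increase $t$, and let $\kappa$ follow the equation
\[\dot\kappa=-\frac{1+M\kappa}{20\Delta_0}\]
until it vanishes. Condition \eqref{region} is preserved, so this happens at some $t\leq3/2$. The final complex is $\CAT(1)$ by Proposition~\ref{infinite}.

Along the way $p=a+1/\kappa$ increases. A proper closed subcomplex of $A$, with the same $p$, has a value of $\kappa$ that is no larger. So all complexes of the deformation are locally $\CAT(1)$, by Lemma~\ref{join}, Proposition~\ref{intervals} and the induction hypothesis.

Let $E=|A^{(1)}|$. Differentiating $Q=\sum w\psi^2+\kappa T^2$ gives $\dot Q=\sum_eh_e^2+(\dot\kappa-\kappa^2E)T^2$, the sum being over the edges of $A$. By \eqref{variation},
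\begin{equation}\label{Ldot}
\dot L(\gamma)=-\sum_e\Area(h_e\circ\gamma)+(\kappa^2E-\dot\kappa)\Area(T\circ\gamma).
\end{equation}

We check the hypothesis of Lemma~\ref{deform} with $B=0$. If it fails, there are parameters $t_i$ increasing to a parameter $t_*$ where the complex is $\CAT(1)$, and systoles $\gamma_i$ with $\dot L(\gamma_i)\geq0$. Their lengths tend to $2\pi$, by the continuity of $\sys$ shown in Step~1 of that lemma. A subsequence converges uniformly to an isometrically embedded circle $\gamma$ of length $2\pi$ at the parameter $t_*$. When periodic 1-convex functions converge uniformly, their derivatives stay bounded and converge almost everywhere. So the right side of \eqref{Ldot} is non-negative for $\gamma$. We show that it is negative.

If $v$ is an endpoint of an edge $e$, then $\psi(e)\geq\psi(v)$. By Lemma~\ref{busemann}, on $\gamma$ we have
\[h_e\geq\Big(\kappa+\frac1{2\Delta}\Big)T-\frac{\lambda_v}{2\Delta}.\]
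Both sides are 1-convex. Hence $\Area(h_e\circ\gamma)\geq(\kappa+\frac1{2\Delta})^2\Area(T\circ\gamma)$, and \eqref{Ldot} is at most
\[-\Big(\frac{E\kappa}\Delta+\frac E{4\Delta^2}+\dot\kappa\Big)\Area(T\circ\gamma).\]
The area is positive because $T>0$.

We have $E\geq\frac23a\geq\frac23\Delta$, and $\Delta\leq\Delta_0$ by Lemma~\ref{short}. So $E/(4\Delta^2)\geq1/(6\Delta_0)$. If $a\geq M/2$, then $E\kappa/\Delta\geq M\kappa/(3\Delta_0)$. If $a<M/2$, then $M\kappa\leq2$ because $p\geq M$. In both cases
\[\frac{E\kappa}\Delta+\frac E{4\Delta^2}\geq\frac{1+M\kappa}{18\Delta_0}>-\dot\kappa.\]
So \eqref{Ldot} is negative, as required.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Take $t=t_0$, $p=M+\frac1{2n}$ and $q=M+\frac1n$. Let $Y$ be the order complex of the closed subcomplexes $U\subset X$ with $\delta(U)\leq M$. These are connected and have at most $M/\eta$ edges. So $Y$ is locally finite, and the group acts on it properly and cocompactly. Its dimension is at most $nM\leq\nu\ell^{5/4}$.

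\paragraph{Simple connectivity.}
Map $X^{(1)}$ to $Y$ by sending an edge $e$ with endpoints $x,x'$ to the path $\{x\},\cl e,\{x'\}$. For each vertex $U$ of $Y$, the connected graph $U^{(1)}$ is sent into the contractible subcomplex spanned by the vertices contained in $U$. Hence $Y$ is connected, and every loop in $Y$ is homotopic to the image of a loop in $X^{(1)}$.

The closure of a face has $\delta\leq\frac32\ell\leq M$, so the boundary of every face has null-homotopic image. Since $X$ is simply connected, so is $Y$.

\paragraph{The metric.}
The function $\omega(s)=(q-s)/(p-s)$ is positive and increasing on $[0,M]$. For $U\subset U'$, prescribe the edge length by
\[\cosh^2|UU'|=\frac{\omega(\delta(U'))}{\omega(\delta(U))}.\]
If $U\subset U'\subset U''$, then $\cosh|UU''|=\cosh|UU'|\cosh|U'U''|$. So each chain is realized by a hyperbolic orthoscheme, in which every such triangle has a right angle at $U'$. These simplices fit together to give an invariant piecewise hyperbolic metric on $Y$.

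\paragraph{The links.}
Let $A$ be a vertex of $Y$, and put $a=\delta(A)$. Because of the right angles, the link of $A$ is the spherical join of the part below $A$ and the part above $A$. An edge whose ends have $\delta$-values $s<s'$ satisfies
\[\tanh^2|UU'|=1-\frac{\omega(s)}{\omega(s')}=\frac{(q-p)(s'-s)}{(p-s)(q-s')}.\]
In a hyperbolic right triangle, the cosine of an acute angle is the hyperbolic tangent of the adjacent side divided by that of the hypotenuse. The squared cosine of the angle at $A$ between $U$ and $U'$ is therefore
\[\frac{(a-s')(p-s)}{(a-s)(p-s')}\quad\text{if }U\subset U'\subset A,\qquad\frac{(q-s')(s-a)}{(q-s)(s'-a)}\quad\text{if }A\subset U\subset U'.\]
Comparing with \eqref{edge}, we see that the link is $D_{t_0}(A,p)*J(A)$.

The second factor is $\CAT(1)$ by Proposition~\ref{upper}. In the first factor $\kappa\leq2n$, and the right side of \eqref{region} equals $2\log M$. So this factor is $\CAT(1)$ by Proposition~\ref{lower}. By the link condition and the Cartan--Hadamard theorem, $Y$ is $\CAT(-1)$.\qed

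\section{Negative curvature for random groups}\label{sec random}

Let $X$ be the universal cover of the presentation complex of $G_\ell(m,d)$. Conditions (b) and (c) come from the following result of Ollivier; see also \cite{Oll05,OW11}.

\begin{thm}[\cite{Oll07}]\label{ollivier}
Let $d<1/2$ and $\varepsilon>0$. A.a.s.\ every reduced van Kampen diagram $D$ of $G_\ell(m,d)$ satisfies $|\partial D|\geq(1-2d-\varepsilon)\ell|D|$, and $X^{(1)}$ is $C\ell$-hyperbolic for a constant $C$ depending only on $d$.
\end{thm}

\paragraph{The inequality for a growing number of faces.}
Condition (a) is the inequality of \cite{Tsa22} for subcomplexes of $X$, except that the number of faces may grow with $\ell$. The argument of Ollivier and Tsai still applies. We give it in the form that we need.

\begin{prop}\label{sparse}
Let $d<1/3$, $0<\beta<1-d$ and $\nu>0$. A.a.s.\ every subcomplex $W\subset X$ with at most $\nu\ell^{5/4}$ edges satisfies $|W^{(1)}|\geq\beta\ell|W|$.
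\end{prop}

\begin{proof}
If the inequality fails, then some $k\leq1+\nu\ell^{1/4}/\beta$ faces have in total $e<\beta\ell k$ edges. The \emph{pattern} of these faces records which of them carry the same relator, and which positions on their boundaries are the same edge of $X$, with orientations.

By Theorem~\ref{ollivier}, we may assume that $X^{(1)}$ has girth greater than $\ell/3$. Cut each boundary into seven arcs of length at most $\ell/6$. The union of two such arcs contains no cycle, so their common edges form a single subpath. It can be placed in at most $3\ell^3$ ways. The number of patterns to consider is therefore at most
\[\sum_k k^k(3\ell^3)^{49k^2}=\exp O(\ell^{1/2}\log\ell).\]

Fix a pattern with $e<\beta\ell k$. Number its relators so that their multiplicities satisfy $\alpha_1\geq\alpha_2\geq\cdots$. Order the letters $(i,s)$, meaning position $s$ of relator $i$, lexicographically. No edge carries the same letter twice, because the two faces concerned would coincide in $X$.

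Call a letter \emph{free} if it is the least letter on every edge that carries it. Let $n_i$ be the number of free letters of relator $i$. Then $\sum\alpha_in_i\leq e<\beta\ell\sum\alpha_i$. By Abel summation, $n_1+\dots+n_i<\beta\ell i$ for some $i\geq1$.

A letter that is not free is determined by an earlier one. So at most $2^i(2m-1)^{\beta\ell i}$ tuples of words can serve as the first $i$ relators. There are at least $(2m-1)^\ell$ cyclically reduced words of length $\ell$, and at most $(2m-1)^{d\ell i}$ ways to choose $i$ distinct relators of the presentation. The pattern thus occurs with probability at most
\[\big(2(2m-1)^{-(1-d-\beta)\ell}\big)^i.\]
This is exponentially small in $\ell$, and the union bound concludes the proof.
\end{proof}

\paragraph{Proof of Theorem \ref{main}.}
Choose $\beta$ with $2/3<\beta<1-d$. By Theorem~\ref{ollivier}, conditions (b) and (c) hold a.a.s.\ with a constant $C$ that depends only on $d$. Let $\nu$ be the number given by Theorem~\ref{criterion} for $\beta$ and $C$. Condition (a) holds a.a.s.\ by Proposition~\ref{sparse}. The group acts freely and cocompactly on $X$, so Theorem~\ref{criterion} applies.\qed

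\paragraph{Proof of Corollary \ref{kazhdan}.}
The group is a.a.s.\ torsion-free, so the action of Theorem~\ref{main} is free. The quotient is a finite locally $\CAT(-1)$ complex. For $d>1/4$ the group a.a.s.\ has property~(T) \cite[Theorem 1.1]{Opp26}. This forces a fixed point in every action on a $\CAT(0)$ cube complex \cite{NR98}.\qed

\begin{rem}\label{limit}
The number $1/3$ comes from the Helly property. To deduce \eqref{coercive} from the isoperimetric inequality we need $t>1/(1-d)$, which means $t>3/2$ when $d\geq1/3$. A single face then has $\delta=(t-1)\ell>t\ell/3$. So the three thirds of its boundary are closed within that face, and they meet pairwise without having a common point. We do not know whether random groups at densities $1/3\leq d<1/2$ act geometrically on $\CAT(0)$ spaces.
\end{rem}

\end{document}
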